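\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\allowdisplaybreaks[4]
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb{R}}
\def\s{\sigma}
\def\t{\theta}
\def\f{\frac}
\def\pa{\partial}
\def\bm{\bar m}
\def\CE{\mathcal{E}}
\def\CF{\mathcal{F}}

\begin{document}

\title[Stability of the compressible Blasius layer]{Downstream Stability of the Blasius Layer for Compressible Fluids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Serrin, a steady incompressible boundary layer on a flat plate converges downstream to the Blasius layer. For a heat-conducting gas the layer is governed by a strongly coupled system without a comparison principle. We prove that the compressible Blasius layer on an insulated or heated plate is nonlinearly asymptotically stable in $x$ at every Mach number, for a range of Prandtl numbers and viscosity laws that includes air and the monatomic gases. Under an explicit condition, which holds for air on an insulated plate up to Mach $7$, it attracts monotone inflow data of arbitrary size that are nowhere colder than the outer stream. The estimates hold for all monotone classical solutions throughout their life span, and for global weak solutions, which we construct on the insulated plate. The proof rests on a relative entropy in Crocco variables, weighted so that the exchange terms between shear and temperature cancel.
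\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
We consider the steady boundary layer of a perfect gas on a flat plate, for $x>0$ and $y>0$:
\begin{align}\label{P}
\begin{cases}
\rho T=1,\qquad (\rho u)_x+(\rho v)_y=0,\\
\rho(uu_x+vu_y)=(T^\omega u_y)_y,\\
\rho(uT_x+vT_y)=\s^{-1}(T^\omega T_y)_y+T^\omega u_y^2 .
\end{cases}
\end{align}
The viscosity is $T^\omega$ and $\s$ is the Prandtl number. The outer velocity and the specific heat $c_p$ are scaled to $1$. The outer temperature is then $T_e=1/((\gamma-1)M^2)$, where $M$ is the Mach number and $\gamma$ the adiabatic exponent, and the stagnation temperature is $T_e+\f12$. Throughout,
\[
0\le\omega<1,\qquad \alpha:=1-\omega,\qquad \tfrac12<\s\le1 .
\]
The usual values for air are $\gamma=1.4$, $\s=0.72$, $\omega=0.76$. Monatomic gases have $\s=\f23$ and $\omega\ge\f12$. Up to scaling, the system of Guo--Wang \cite{GW1} is the case $\omega=0$, $\gamma=2$.

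We prescribe
\begin{align}\label{BC}
(u,T)|_{x=0}=(u_0,T_0),\qquad (u,v)|_{y=0}=0,\qquad \lim_{y\to\infty}(u,T)=(1,T_e).
\end{align}
The wall is either insulated (NBC) or heated to a constant temperature (DBC):
\begin{align}\label{wall}
T_y|_{y=0}=0\ \ \mbox{for NBC},\qquad T|_{y=0}=T_w\ge T_e+\tfrac12\ \ \mbox{for DBC}.
\end{align}

\smallskip
\noindent{$\bullet$ \it The incompressible layer:} At constant density and viscosity, the von Mises transformation turns the Prandtl equations into one scalar parabolic equation. Serrin \cite{Serrin} used its comparison principle to show that solutions approach the self-similar Blasius layer as $x\to\infty$. This explains why a single profile describes the layer regardless of the inflow. The same reduction works for \eqref{P} when $\omega=1$, because the velocity then decouples.

\smallskip
\noindent{$\bullet$ \it The thermal coupling:} For $\omega<1$, in terms of the stream function $\psi=\int_0^y\rho u\,dy'$, the system \eqref{P} reads
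\begin{align}\label{VM}
u_x=(ku_\psi)_\psi,\qquad T_x=\s^{-1}(kT_\psi)_\psi+ku_\psi^2,\qquad k:=uT^{-\alpha}.
\end{align}
Friction heats the gas to a temperature of order $M^2T_e$, and the temperature changes the diffusivity at leading order. There is no comparison principle, and the coupling does not fade downstream because \eqref{VM} is scale invariant. Local solutions for $\omega=0$ were constructed in \cite{GW1}. We ask whether the layer still becomes self-similar as $x\to\infty$.

\subsection{The compressible Blasius layer}
Let $X:=\sqrt{1+2x}$. A self-similar solution $(\bar u,\bar T)$ has shear stress $\bar T^\omega\bar u_y=g(\bar u)/X$ and temperature $\bar T=h(\bar u)$. Thus
\begin{align}\label{SS}
\f yX=\int_0^{\bar u}\f{h^\omega}{g}\,du ,
\end{align}
where $(g,h)$ solves Crocco's equations on $0\le u<1$:
\begin{align}\label{ODE}
\begin{cases}
gg''=-uh^{-\alpha},\qquad (g^{1-\s}h')'=-\s g^{1-\s},\\
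g'(0)=g(1)=0,\qquad h(1)=T_e,\\
h'(0)=0\ \mbox{for NBC},\qquad h(0)=T_w\ \mbox{for DBC}.
\end{cases}
\end{align}
We write $T_w:=h(0)$ for NBC as well.

\begin{theorem}\label{thm1}
For every $T_e>0$, the problem \eqref{ODE} has exactly one solution in $C[0,1]\cap C^2[0,1)$ with $g,h>0$ on $[0,1)$. The function $h$ is decreasing, and $T_w\le T_e+\f12$ for NBC.
\end{theorem}

\subsection{Downstream stability}
We call smooth data $(u_0,T_0)$ {\it admissible} if $u_0(0)=0$, $u_0'>0$, $T_0>0$, and
\begin{align}\label{data}
|\pa_y^j(1-u_0,T_0-T_e)|\le \f{C_j}{(1+y)^{3}}\quad(j\ge0),\qquad \int_0^\infty\sqrt{1-u_0}\,|\log u_0'|\,dy<\infty .
\end{align}
A {\it regular solution} on $[0,L)$, $L\le\infty$, is a $C^4$ solution of \eqref{P}--\eqref{wall} on $[0,L)\times[0,\infty)$ with $T>0$ and $u_y>0$ that obeys the first bound in \eqref{data} for $j\le2$, locally uniformly in $x$. Weak solutions are defined in Section \ref{sec5}.

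Since $u_y>0$, we may use $u$ as an independent variable. We compare shear and temperature with the Blasius layer at equal values of $u$:
\begin{align}\label{RN}
R:=\f{XT^\omega u_y}{g(u)},\qquad \t:=\f{T}{h(u)},\qquad N:=\f{\t^{-\alpha}}{R}.
\end{align}
Put $\bm:=-g''$, $\Psi(r):=r\log r-r+1$ and $f(r):=r-1-\log r$. The relative entropy is
\begin{align}\label{CE}
\CE(x):=\int_0^1\bm\,\big[w\Psi(N)+hNf(\t)\big]\,du,
\end{align}
with the weight
\begin{align}\label{w}
w(u):=g(u)^{1-\s}\int_u^1g^{\s-1}|h'|\,dr\ \ \mbox{if }\s<1,\qquad w:=g\ \ \mbox{if }\s=1 .
\end{align}
Since $\bm N\,du=d\psi/X$ and $w+h-T_e\le C\sqrt{1-u}$ (Lemma \ref{lemw}), $\CE(0)$ is finite for admissible data.

We measure convergence in two ways. In the variable $z=\psi/X$ the Blasius layer does not depend on $x$, and we ask that
\begin{align}\label{C1}
\|u-\bar u\|_{L^\infty_z}^8+\|\sqrt T-\sqrt{\bar T}\|_{L^2_z}^4\le C\,\CE(0)\big(1+\CE(0)\big)(1+x)^{-\lambda}.
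\end{align}
In the physical variables we set, for $Y>0$,
\[
\Delta_Y(x):=\min\Big\{1,\sup_{0\le y\le YX}\big(|u-\bar u|+X|u_y-\bar u_y|+|T-\bar T|\big)\Big\},
\]
which controls in particular the skin friction and the wall temperature, and we ask that
\begin{align}\label{C2}
\int_0^L\Delta_Y(x)^2(1+x)^{\lambda-1}dx\le C_Y\,\CE(0)\qquad\mbox{for all }Y>0 .
\end{align}
We say that admissible data are {\it attracted to the Blasius layer} if, for some $\lambda>0$ and constants $C,C_Y$ independent of $L$, both of the following hold.
\begin{enumerate}
\item[(a)] Every regular solution with these data satisfies \eqref{C1} and \eqref{C2}.
\item[(b)] For NBC, there is a weak solution on $0<x<\infty$ with these data that satisfies \eqref{C1} for almost every $x$, and \eqref{C2} with $L=\infty$.
\end{enumerate}
For $\s<1$ the results involve the number
\begin{align}\label{d}
d:=\f{2\s-1}{\s(1-\s)}\cdot\f{T_w}{\alpha(T_w-T_e)} .
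\end{align}

\begin{theorem}[Stability at every Mach number]\label{thm2}
Let $\s<1$ and $d>\f52$. There is $\varepsilon>0$ such that all admissible data with
\[
\CE(0)\le\varepsilon,\qquad T_0\ge(1-\varepsilon)h(u_0)
\]
are attracted to the Blasius layer. The constants $\varepsilon,\lambda,C,C_Y$ do not depend on the data.

The condition $d>\f52$ holds for every Mach number and every wall in \eqref{wall} if $\s\ge\f23$ and $\omega\ge\f25$, and also if $\s\ge\f34$ and $\omega\ge0$.
\end{theorem}

For large data we need a condition on a number $\t_*\in(0,1)$. With $q_*:=\t_*^{-\alpha}-1$, it is
\begin{align}\label{H}
\begin{cases}
(d+2)\,q_*^2<(4d-1)f(1+q_*),\\
(1+\s)^2q_*^2<4\s d\,\alpha^2(1+q_*)(1-\s q_*)f(\t_*).
\end{cases}
\end{align}

\begin{theorem}[Serrin's theorem for a gas]\label{thm3}
Let $(u_0,T_0)$ be any admissible data and $\t_*:=\inf T_0/T_w$. If $\s<1$ and \eqref{H} holds, or if $\s=1$, then the data are attracted to the Blasius layer. The constants $\lambda,C,C_Y$ depend on the data only through $\inf T_0$.

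In particular, all admissible data with $T_0\ge T_e$ are attracted in each of the following cases:
\begin{enumerate}
\item[(i)] air $(\gamma=1.4,\ \s=0.72,\ \omega=0.76)$ with $T_w\le10.8\,T_e$, which includes the insulated plate at all Mach numbers $M\le7$;
\item[(ii)] any $\omega$ and any $\s\ge\f23$, with $(T_w/T_e)^{1-\omega}\le\f75$;
\item[(iii)] any $\omega$, any Mach number, and $\s=1$.
\end{enumerate}
\end{theorem}

\begin{remark}
Theorem \ref{thm3} has no smallness assumption on the data, and neither theorem restricts $\sup T_0$ or the pointwise size of the shear. Theorem \ref{thm2} applies, for instance, to admissible perturbations of the Blasius data that are small in $C^1$ and supported in a fixed interval.
\end{remark}

\begin{remark}
We do not prove attraction of large data at all Mach numbers when $\s<1$. Cooled walls and non-monotone data are not treated, and the rates are not claimed to be optimal. We also do not prove that the weak solutions in {\rm(b)} are unique or smooth. Stability refers to the evolution in $x$ under \eqref{P}; time-dependent instabilities of the Navier--Stokes equations are a separate matter.
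\end{remark}

\subsection{Shear entropy and thermal entropy}
Write $'=\pa_u$. The evolution of the thermal part of \eqref{CE} contains only one term without a sign,
\begin{align}\label{cross1}
\f{1-\s}{\s}\int gh'R'\log\t\,du .
\end{align}
It carries the temperature gradient of the background, which is large relative to $T_e$ at high Mach number. For an arbitrary weight $w$, the shear part of \eqref{CE} produces a term of the same form,
\begin{align}\label{cross2}
-\alpha\int(gw'-g'w)R'\log\t\,du .
\end{align}
The weight \eqref{w} solves $gw'-g'w=gh'-\s g'w$. Hence $h'$ disappears when we add $\alpha\s/(1-\s)$ times \eqref{cross1} to \eqref{cross2}. The remaining terms are handled by adding one exact derivative, which acts as a nonlinear Hardy inequality. The sign of the entropy production then reduces to the two scalar inequalities \eqref{H}. They involve no bound on $R$, and the profile enters only through $d$, which stays bounded below as $M\to\infty$.

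The one pointwise bound we need is $\t\ge\t_*$. In Theorem \ref{thm3} it comes from the minimum principle for $T$. In Theorem \ref{thm2} it is recovered from the smallness of the entropy by De Giorgi's local boundedness estimate.

\subsection{Literature review}
The incompressible steady theory goes back to Oleinik; see \cite{OS}. Convergence to the Blasius layer is due to Serrin \cite{Serrin}; see also Peletier \cite{Pel}. Rates were obtained by Iyer \cite{Iyer} for small perturbations and by Wang--Zhang \cite{WZ} for large ones. Jia--Lei--Yuan \cite{JLY} found the sharp rate; see also Gao--Zhao \cite{GZ}, and Li--Wang \cite{LW} for a wall with suction. Such decay underlies the global inviscid limit of Iyer--Masmoudi \cite{IM}. The large-data results in this list rely on the scalar structure of the equation.

For gases, the self-similar layer is classical \cite{Sch}. Existence theorems for compressible similarity solutions were given by Ho--Wilson \cite{HW} and McLeod--Serrin \cite{MS}; we include the short proof of Theorem \ref{thm1} for completeness. Guo--Wang \cite{GW1} solved \eqref{P} with $\omega=0$ on a short interval in $x$, and in \cite{GW2} they justified the corresponding Prandtl expansion. See \cite{GGW,WZh} for other compressible boundary layer problems. We are not aware of an earlier proof of downstream stability for the coupled system \eqref{P}, even for small perturbations.

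The function $hf(T/h)$ is the usual thermodynamic relative entropy \cite{Daf,FN}. Entropies in self-similar variables are a standard tool for nonlinear diffusion \cite{CT}, and weighting a relative entropy by a function of the background is familiar from the stability theory of shocks \cite{KV}. What is new here is the pairing of the two entropies in Crocco variables through the weight \eqref{w}.

\smallskip
\noindent{\it Organization of the paper:} Section \ref{sec2} treats the profile and the weight. Section \ref{sec3} proves the entropy inequality. Section \ref{sec4} derives pointwise information from it, and Section \ref{sec5} proves Theorems \ref{thm2} and \ref{thm3}. Appendix \ref{appA} solves an approximate problem, and Appendix \ref{appB} checks the explicit parameter ranges.

\section{Construction of the Compressible Blasius Layer}\label{sec2}

\subsection{Existence and uniqueness}
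\begin{lemma}\label{lemg}
For each positive $a\in C[0,1]$ there is a unique $g=G[a]\in C[0,1]\cap C^2[0,1)$, positive on $[0,1)$, with $gg''=-ua$ and $g'(0)=g(1)=0$. If $a_1\le\ell^2a_2$, then $G[a_1]\le\ell\,G[a_2]$. For each $\nu\in(0,1)$,
\begin{align}\label{gb}
g(0)(1-u)\le g(u)\le C_\nu(1-u)^{1-\nu}.
\end{align}
\end{lemma}

\noindent{\bf Proof.} Let $g_1,g_2$ be positive on $[0,1)$, satisfy the boundary conditions, and obey $-g_1g_1''\le ua\le-g_2g_2''$. Then $g_1-g_2$ is convex wherever it is positive, and the boundary conditions force $g_1\le g_2$. This gives uniqueness and the comparison statement.

The function $c(1-u^3)$ is a subsolution for small $c$, and $C(1-u^2)^{1-\nu}$ is a supersolution for large $C$. Solving between them on $[0,1-1/j]$ and letting $j\to\infty$ gives a solution with the upper bound in \eqref{gb}. The lower bound follows from concavity. $\hfill\Box$

\medskip
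\noindent{\bf Proof of Theorem \ref{thm1}.} Given $g$, put $\Lambda(r,s):=\int_r^sg^{\s-1}$. The linear problem for $h$ in \eqref{ODE} has the unique solution
\[
h(u)=T_e+\s\int_0^1\Lambda(u\vee r,1)\,g(r)^{1-\s}dr
\]
for NBC, and
\[
h(u)=T_e+(T_w-T_e)\f{\Lambda(u,1)}{\Lambda(0,1)}+\s\int_0^1\f{\Lambda(0,u\wedge r)\Lambda(u\vee r,1)}{\Lambda(0,1)}\,g(r)^{1-\s}dr
\]
for DBC. Inserting $g=G[h^{-\alpha}]$ defines a map of $\{h\in C[0,1]:h\ge T_e\}$ into itself, whose fixed points are the solutions of \eqref{ODE}. This set is complete for the distance $\|\log(h_1/h_2)\|_\infty$.

By Lemma \ref{lemg}, $\|\log(g_1/g_2)\|_\infty\le\f\alpha2\|\log(h_1/h_2)\|_\infty$. Each term in the two formulas is nonnegative and contains at most four factors of the form $\Lambda^{\pm1}$ or $g^{1-\s}$. The map therefore has Lipschitz constant at most $2\alpha(1-\s)<1$, and it has a unique fixed point.

By concavity, $g(r)/g(s)\le(1-r)/(1-s)$ for $r\le s$. Hence
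\[
\s\int_0^1\Lambda(r,1)g(r)^{1-\s}dr\le\int_0^1(1-r)\,dr=\tfrac12 .
\]
This is the bound on $T_w$ for NBC. For either wall, integrating \eqref{ODE} gives
\begin{align}\label{Pdef}
-g^{1-\s}h'=P(u):=P_0+\s\int_0^ug^{1-\s}.
\end{align}
Here $P_0=0$ for NBC. For DBC, $T_w-T_e\le P_0\Lambda(0,1)+\f12$, so $P_0\ge0$ by \eqref{wall}. Thus $h$ is decreasing. $\hfill\Box$

\subsection{Estimates on the weight}
We use the notation
\[
\xi:=-g',\qquad H:=h-T_e,\qquad\mbox{so that}\quad \xi'=\bm=uh^{-\alpha}/g .
\]
Concavity gives $\xi\le g/(1-u)$. The function $\xi$ is unbounded, since otherwise $g\le C(1-u)$ and $\int_0^1\bm=\infty$. Hence $\int_0^1du/g=\infty$, and \eqref{SS} defines $\bar u$ for all $y\ge0$. In the variable $z=\psi/X$ we have $\bar u=\xi^{-1}(z)$. This function is uniformly $\f12$-H\"older because $\xi'\ge cu$.

\begin{lemma}\label{lemw}
Let $J:=gw'+\xi w$ and $\f12<p<\s$. The weight $w$ is decreasing, and
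\begin{align}\label{wb}
c(1-u)\le H\le Cw,\qquad w(1+\xi)+|J|\le C(1-u)^p .
\end{align}
If $\s=1$, then $J=0$. If $\s<1$, then
\begin{gather}
J=\s\xi w+gh',\qquad J'=\s\bm w-\s(1-\s)\f{\xi^2w}{g}-\s g\le\s\bm w,\label{J}\\
-gw'\ge\s\xi w,\qquad w\le\f{\s}{2\s-1}H .\label{wkey}
\end{gather}
\end{lemma}

\noindent{\bf Proof.} 1. By \eqref{Pdef}, $|h'|\ge\s u$, so $H\ge\f\s2(1-u)$. If $\s=1$, then $h'$ is bounded and the remaining claims follow from \eqref{gb}.

Let $\s<1$. The integral in \eqref{w} converges because $g^{\s-1}|h'|=Pg^{2\s-2}$ and $\s>\f12$. From \eqref{w} and \eqref{Pdef},
\begin{align}\label{wode}
gw'=-(1-\s)\xi w+gh',\qquad (gh')'=-\s\xi h'-\s g .
\end{align}
These identities give $w'\le0$ and \eqref{J}.

2. The ratio $P'/\xi'=\s g^{2-\s}h^\alpha/u$ is decreasing, and $P(0)\ge0=\xi(0)$. So $P/\xi$ is nonincreasing. For $\beta>0$ this yields
\[
\int_u^1Pg^{\beta-1}=\f1\beta\int_u^1\f P\xi\,(-g^\beta)'\le\f{Pg^\beta}{\beta\xi}(u).
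\]
With $\beta=2\s-1$ we get $g|h'|\ge(2\s-1)\xi w$. By \eqref{wode}, this is the first inequality in \eqref{wkey}.

With $\beta=\s$ we get $g|h'|\ge\s\xi H$, which says that $H/g^\s$ is nonincreasing. Therefore
\[
H(u)\le w(u)\le\int_u^1\Big(\f{H(u)}{H(r)}\Big)^{\f{1-\s}\s}|H'(r)|\,dr=\f{\s}{2\s-1}H(u).
\]
Finally $w+g|h'|\le Cg^\s$, so \eqref{wb} follows from \eqref{gb}. $\hfill\Box$

\section{The Relative Entropy Estimate}\label{sec3}

\subsection{The $\delta$-approximate problem}
Weak solutions for NBC will be limits of solutions of a uniformly parabolic problem. Fix a smooth nonincreasing $\chi$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$. For small $\delta>0$ consider
\begin{align}\label{app}
\begin{cases}
u_x=(ku_\psi)_\psi,\qquad T_x=\s^{-1}(kT_\psi)_\psi+\chi(\delta T)\,ku_\psi^2,\qquad k=uT^{-\alpha},\\
u=\delta,\quad T_\psi=0\quad\mbox{at }\psi=0 .
\end{cases}
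\end{align}
Regard $u_0,T_0$ as functions of $\psi$, and define $\psi_\delta$ by $u_0(\psi_\delta)=\delta$. The initial data for \eqref{app} are
\begin{align}\label{appdata}
u_0(\psi_\delta+\psi)\qquad\mbox{and}\qquad T_0\big(\psi_\delta+(1-\chi(\psi/\delta))\psi\big).
\end{align}
We always take $\delta\le\f14$ and $1/\delta\ge\max(T_w,\sup T_0)$.

\begin{lemma}\label{lemapp}
The problem \eqref{app}--\eqref{appdata} has a global solution, smooth except at the corner, with $u_\psi$ and $T_\psi$ continuous up to the corner. It satisfies $u_\psi>0$ and $\inf T_0\le T\le2/\delta$. For $\psi\ge1$ and $j\le2$ we have $|\pa_\psi^j(1-u,T-T_e)|\le C\psi^{-3}$, locally uniformly in $x$.
\end{lemma}

The proof is in Appendix \ref{appA}. In Sections \ref{sec3} and \ref{sec4}, a {\it solution} is either this one or a regular solution. In the second case we put $\delta=0$, and the equations in \eqref{app} reduce to \eqref{VM}. In both cases
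\begin{align}\label{minT}
T\ge\inf T_0 .
\end{align}
To see this, test the temperature equation with $(\ell-T)_+$, where $\ell<\inf T_0\le T_e$.

\subsection{Reformulation}
We use $t=\log X$ and $u\in[\delta,1)$ as independent variables, so that $\pa_t=X^2\pa_x$. Put $m:=\psi_u/X$ and $\tau:=Xku_\psi$. Then $m\tau=k$, and the first equation of \eqref{app} says that $\psi_t=-X\tau'$. By the chain rule,
\begin{align}\label{Cr}
m_t+m+\tau''=0,\qquad mT_t=\s^{-1}(\tau T')'-\tau'T'+\chi(\delta T)\tau .
\end{align}
At the wall $u=\delta$ we have $\psi=0$, hence $\tau'=0$. In the notation \eqref{RN}, $\tau=gR$ and $m=\bm N$. We also set
\begin{align}\label{not}
\kappa:=\t^{-\alpha}=NR,\qquad q:=\kappa-1,\qquad b:=\log\kappa,\qquad \Phi:=\f{gR'}R,\qquad B:=gb' .
\end{align}

\subsection{Estimate on the shear}
\begin{lemma}\label{lemshear}
Every solution satisfies
\begin{align}\label{shear}
&\pa_t\big[\bm w\Psi(N)\big]+\big[wgR'\log N+J\Psi(R)\big]'\nonumber\\
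&\qquad=-\f{wR}g(\Phi^2-B\Phi)+\bm w(R-N)\log N+JbR'+J'\Psi(R).
\end{align}
\end{lemma}

\noindent{\bf Proof.} Since $g''=-\bm$, the first equation in \eqref{Cr} reads
\[
\bm N_t=\bm(R-N)-g^{-1}(g^2R')' .
\]
Multiply by $w\log N$. The last term becomes
\[
-(wgR'\log N)'+wgR'(\log N)'+JR'\log N .
\]
In the last two terms insert $\log N=b-\log R$, and use $R'\log R=(\Psi(R))'$. $\hfill\Box$

\subsection{Estimate on the temperature}
\begin{lemma}\label{lemtemp}
With $\Pi:=hf(\t)$, every solution satisfies
\begin{align}\label{temp}
\pa_t(m\Pi)+\Big[\tau'\Pi-\f\tau\s\Pi'\Big]'\le-m\Pi-\f{\tau h}\s|(\log\t)'|^2+\f{1-\s}\s\,gh'R'\log\t .
\end{align}
\end{lemma}

\noindent{\bf Proof.} Let $\zeta=\log\t$. Then $\Pi_t=(1-\t^{-1})T_t$ and $\Pi'=(1-\t^{-1})T'-h'\zeta$. Wherever $\chi(\delta T)\ne1$ we have $\t>1$. So \eqref{Cr} gives
\[
\pa_t(m\Pi)+m\Pi\le-(\tau'\Pi)'-\tau'h'\zeta+\s^{-1}(1-\t^{-1})(\tau T')'+\tau(1-\t^{-1}).
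\]
Since $T'/\t=h\zeta'+h'$,
\[
(1-\t^{-1})(\tau T')'=(\tau\Pi')'+(\tau h')'\zeta-\tau h\zeta'^2 .
\]
The profile equation $(gh')'=-\s\xi h'-\s g$ and $\tau=gR$ imply
\[
\s^{-1}(\tau h')'-\tau'h'=-\tau+\tfrac{1-\s}\s\,gh'R' .
\]
This proves \eqref{temp} with the additional term $\tau(1-\t^{-1}-\zeta)=-\tau f(1/\t)\le0$ on the right. $\hfill\Box$

\subsection{Conclusion}
For the rest of this section we assume
\begin{align}\label{standing}
\t\ge\t_*\ \mbox{ for }0\le x\le x_1,\qquad\mbox{and \eqref{H} holds if }\s<1 .
\end{align}
Unless stated otherwise, constants depend only on $\s,\omega,T_e,T_w,\t_*$. For $\s<1$ put $K:=\alpha\s/(1-\s)$ and
\begin{align*}
e&:=\bm w\Psi(N)+Km\Pi,\\
\CF&:=wgR'\log N+J\Psi(R)+\s\xi wRf(\kappa)+K\Big(\tau'\Pi-\f\tau\s\Pi'\Big).
\end{align*}
For $\s=1$ we omit the term with $f(\kappa)$, and $K$ is a large constant chosen below.

\begin{lemma}\label{lemmono}
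The function $f(1+q)/q^2$ decreases on $(-1,\infty)$ and equals $\f12$ at $q=0$. The function $A(\t):=\alpha^2\kappa f(\t)/q^2$ increases on $(0,1]$ to $A(1)=\f12$, and $A\ge\f12$ on $[1,\infty)$.
\end{lemma}

\noindent{\bf Proof.} We have $f(1+q)/q^2=\int_0^1s(1+sq)^{-1}ds$. With $\zeta=\log\t=-b/\alpha$,
\[
A=\f{f(e^\zeta)}{\zeta^2}\cdot\f{b^2}{2(\cosh b-1)},\qquad \f{f(e^\zeta)}{\zeta^2}=\int_0^1(1-s)e^{s\zeta}ds .
\]
For $\zeta\le0$ both factors of $A$ increase with $\zeta$. For $\zeta\ge0$ we have $\zeta\ge|b|$, so the first factor is at least $f(e^{|b|})/b^2\ge(\cosh b-1)/b^2$. $\hfill\Box$

\begin{lemma}[Pointwise entropy inequality]\label{lemkey}
There are $c,C_0>0$ such that
\begin{align}\label{key}
e_t+\CF'\le-c\,(e+\mathsf d),\qquad \mathsf d:=\f{wR}g(\Phi^2+B^2)+\bm w\,(R-C_0)_+ .
\end{align}
\end{lemma}

\noindent{\bf Proof.} 1. Let $\s<1$. Add $K$ times \eqref{temp} to \eqref{shear}. By \eqref{J} and $b=-\alpha\log\t$, the terms containing $h'$ cancel:
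\begin{align}\label{cancel}
JbR'+K\f{1-\s}\s gh'R'\log\t=\s\xi w\,bR'=\f{wR}g\,\s\xi b\,\Phi .
\end{align}
Next, \eqref{wkey} and $(f(\kappa))'=qb'$ give
\[
\big[\s\xi wRf(\kappa)\big]'\le\f{wR}g\Big\{\s\xi\big(f(\kappa)\Phi+qB\big)-\s^2\xi^2f(\kappa)\Big\}+\s\bm wRf(\kappa).
\]
Add this too, and use $b+f(\kappa)=q$ and $J'\le\s\bm w$. The result is
\begin{align}\label{sum}
e_t+\CF'\le-\f{wR}g\Big\{\Phi^2-B\Phi+\hat dB^2-\s\xi q(\Phi+B)+\s^2\xi^2f(\kappa)\Big\}+\bm wZ,
\end{align}
where
\begin{gather*}
Z:=(R-N)\log N+\s\Psi(R)+\s Rf(\kappa)-NF,\\
\hat d:=\f{Kh}{\s\alpha^2w},\qquad F:=\f{K\Pi}w=\s\alpha^2\hat d\,f(\t).
\end{gather*}
By \eqref{wkey} and $h\le T_w$, we have $\hat d\ge d$.

2. The first inequality in \eqref{H} implies $d>\f14$. So $Q:=\Phi^2-B\Phi+dB^2$ is positive definite, and
\[
(\Phi+B)^2\le\f{4(d+2)}{4d-1}\,Q .
\]
Since $q\le q_*$, Young's inequality, \eqref{H} and Lemma \ref{lemmono} give, for small $c>0$,
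\[
\s\xi|q(\Phi+B)|\le(1-c)Q+\f{(d+2)\s^2\xi^2q^2}{(1-c)(4d-1)}\le(1-c)Q+\s^2\xi^2f(\kappa).
\]
Hence the brace in \eqref{sum} is at least $cQ$.

3. We have $\Psi(R)+Rf(\kappa)=R(q-1-\log N)+1$. Also $R\log N\le R(N-1)=\kappa-R$ and $N\log N=\Psi(N)+N-1$. Therefore
\begin{align}\label{Z}
Z\le2+(1-\s)q-(1-\s q)R-(1+F)N-\Psi(N).
\end{align}
By \eqref{H}, $1-\s q\ge1-\s q_*>0$. Put $F_c=(1-c)F$. Since $RN=\kappa$,
\[
(1-\s q)R+(1+F_c)N\ge2\sqrt{(1-\s q)\kappa(1+F_c)} .
\]
Moreover,
\[
4(1-\s q)\kappa(1+F_c)-\big(2+(1-\s)q\big)^2=q^2\Big\{4(1-c)\s\hat d\,(1-\s q)A(\t)-(1+\s)^2\Big\}.
\]
For small $c$ the right side is nonnegative, by Lemma \ref{lemmono} and the second inequality in \eqref{H}. Thus $Z\le-\Psi(N)-cNF$, which gives $\bm wZ\le-ce$.

From \eqref{Z} we also have $Z\le C-(1-\s q_*)R$. As $Z\le0$, this implies $Z\le-c(R-C_0)_+$. Averaging the two bounds on $Z$ proves \eqref{key} for $\s<1$.

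4. Let $\s=1$. Then $J=0$ and the last term of \eqref{temp} vanishes. So \eqref{sum} holds without the terms containing $\xi$, and with
\[
Z=(R-N)\log N-NF\le2+q-R-(1+F)N-\Psi(N).
\]
Choose $K$ so large that $\hat d\ge1$ and $2\hat dA(\t_*)\ge1$ on $[0,1)$. The brace is then positive definite. Also $4\kappa(1+F/2)\ge4\kappa+q^2=(2+q)^2$, so $Z\le-\Psi(N)-\f12NF$. We finish as in Step 3. $\hfill\Box$

\medskip
Define
\[
E:=\int_\delta^1e\,du,\qquad D:=\int_\delta^1\mathsf d\,du .
\]
For $\delta=0$, $E$ is comparable to $\CE$. The data \eqref{appdata} have the same $m(u)$ on $[\delta,1)$ as the original data, and their temperature differs by $o(1)$ on a set shrinking to the wall. So their entropy $E(0)$ converges to that of $(u_0,T_0)$ as $\delta\to0$.

The quantity $D$ controls $\int_\delta^{1/2}|(\sqrt R)'|^2$ and $\int_{1/4}^{1/2}(R-C_0)_+$. Hence
\begin{align}\label{trace}
R|_{u=\delta}\le C\Big(1+\int_\delta^{1/2}\mathsf d\,du\Big).
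\end{align}

\begin{proposition}\label{prop}
Under \eqref{standing} there are $\lambda,\delta_0,C>0$ such that, for $0\le\delta\le\delta_0$ and $x\le x_1$,
\begin{align}\label{main}
X^{2\lambda}E+\lambda\int_0^{\log X}\exp(2\lambda t)\,(E+D)\,dt\le E(0)+C\delta X^{2\lambda}.
\end{align}
\end{proposition}

\noindent{\bf Proof.} We write the formulas for $\s<1$. For $\s=1$ the terms containing $J$ and $f(\kappa)$ are absent.

1. {\it The flux at the wall.} There $\tau'=0$, that is, $gR'=\xi R$. If $\delta=0$, then $\xi=0$, and $\Pi'=0$ for both NBC and DBC. So $\CF=gh'\Psi(R)\le0$.

If $\delta>0$, then $T'=0$ and $\xi+|h'|\le C\delta$. Using $J\le\s\xi w$, $R\log N\le\kappa$, $h'\le0$ and $\t\ge\t_*$, we find
\[
\CF\le\xi w\big[(1-\s)R\log N+\s R(q-1)+\s\big]+\f K\s gh'R\log\t\le C\delta(1+R).
\]

2. {\it The flux at infinity.} Let $\chi_j:=\chi(\psi-j)$. Since $\psi_t=-X\tau'$ and $d\psi=Xm\,du$, Lemma \ref{lemkey} gives
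\begin{align}\label{loc}
\f d{dt}\int\chi_j^2e\,du+c\int\chi_j^2(e+\mathsf d)\,du\le\CF|_{u=\delta}+\int(\chi_j^2)_\psi\Big(\CF-\f{\tau'e}m\Big)d\psi .
\end{align}
Here
\[
\CF-\f{\tau'e}m=wR(\Phi-\xi)\Big(1-\f1N\Big)+\xi wR\log N+J\Psi(R)+\s\xi wRf(\kappa)-\f K\s\tau\Pi' .
\]
In this step $C_1$ may depend on the solution and on $x_1$. We have $C_1^{-1}\le\kappa\le C_1$, $1/N\le C_1R$, and $\mathsf d\,du\ge C_1^{-1}wR^2\Phi^2d\psi$. By Young's inequality and \eqref{wb}, the last term of \eqref{loc} is at most
\[
\f c2\int\chi_j^2\mathsf d\,du+C_1\int_j^\infty W\,d\psi,\qquad W:=(1-u)^p(1+R^2)+|T_\psi|+|h'(u)|u_\psi .
\]
For $\psi\ge1$ and all $r>0$,
\[
0\le1-u(\psi+r)\le1-u(\psi)-ru_\psi(\psi)+C_1r^2 .
\]
Hence $u_\psi\le C_1\sqrt{1-u}$, and $R\le C_1(1-u)^{-1/2}$ by \eqref{gb}. Also $R\,d\psi=X\bm\kappa\,du\le C_1du/(1-u)$. Since $p>\f12$,
\[
\int_1^\infty(1-u)^pR^2d\psi\le C_1\int_0^1(1-u)^{p-\f32}du<\infty .
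\]
The other terms of $W$ are integrable by the decay of the solution and because $h'\in L^1$. These bounds are uniform for $x\le x_1$. Thus $\int_j^\infty Wd\psi\to0$ in $L^1_t$.

3. For small $\delta$ and large $j$, \eqref{trace} absorbs the term $C\delta R$ of Step 1 into the left side of \eqref{loc}. Multiply \eqref{loc} by $\exp(2\lambda t)$ with $\lambda=c/4$, integrate in $t$, and let $j\to\infty$. Monotone convergence gives \eqref{main}. $\hfill\Box$

\section{Pointwise Estimates}\label{sec4}

\subsection{Distance to the Blasius layer}
\begin{lemma}\label{lemMises}
With $\bar E:=E+\delta$, at each $x$ we have
\[
\|u-\bar u\|_{L^\infty_z}^8+\|\sqrt T-\sqrt{\bar T}\|_{L^2_z}^4\le C\bar E(1+\bar E).
\]
\end{lemma}

\noindent{\bf Proof.} Extend $N$ by $0$ to $u<\delta$, so that $z(u)=\int_0^u\bm N$. Note that $\int_0^1\bm w<\infty$ and $|N-1|\le C(\sqrt{\Psi(N)}+\Psi(N))$. Hence
\[
\eta:=\int_0^1\bm w|N-1|\,du\le C(\sqrt{\bar E}+\bar E).
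\]
Since $w$ decreases and $w\ge c(1-u)$, we get $|z(u)-\xi(u)|\le C\eta/(1-u)$. Where $1-u\ge\sqrt\eta$, the H\"older continuity of $\bar u=\xi^{-1}$ gives $|u-\bar u|\le C\eta^{1/4}$. For larger $z$, monotonicity shows that both $u$ and $\bar u$ lie in $[1-C\eta^{1/4},1]$. This proves the bound on $u$.

For the temperature, $(\sqrt\t-1)^2\le f(\t)$ and $dz=m\,du$ give $\|\sqrt T-\sqrt{h(u)}\|_{L^2_z}^2\le CE$. By Fubini's theorem,
\[
\int_0^\infty|h(u)-h(\bar u)|\,dz=\int_0^1|h'(r)|\,|z(r)-\xi(r)|\,dr\le\int_0^1H\bm|N-1|\,du\le C\eta .
\]
The left side dominates $\|\sqrt{h(u)}-\sqrt{\bar T}\|^2_{L^2_z}$. $\hfill\Box$

\begin{lemma}\label{lemphys}
Let $\f12\le u_1<1$. If $E+D$ is small enough at some $x$, depending on $u_1$, then
\begin{align}\label{H1}
\|(R-1,\t-1)\|_{H^1(\delta,u_1)}\le C(u_1)\sqrt{E+D}.
\end{align}
For $\delta=0$ we have $\Delta_Y^2\le C_Y(E+D)$ at every $x$.
\end{lemma}

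\noindent{\bf Proof.} At some point of $[\f14,\f12]$ we have $\Psi(N)+Nf(\t)\le CE$. There $N$, $\t$ and $R=\t^{-\alpha}/N$ are within $C\sqrt E$ of $1$. Since $\|(\sqrt R)'\|_{L^2(\delta,u_1)}^2\le CD$, the bound on $R$ follows. Then $R\ge\f12$, so $\|b'\|^2_{L^2(\delta,u_1)}\le CD$, and the bound on $\t$ follows.

For $\delta=0$,
\[
\f yX=\int_0^u\f{\t^\omega}R\,\f{h^\omega}g\,dr,\qquad T=\t h(u),\qquad Xu_y=\f{Rg(u)}{T^\omega}.
\]
Choose $u_1$ with $\int_0^{u_1}h^\omega/g\ge2Y$ and compare with \eqref{SS}. For small $E+D$, \eqref{H1} gives the claim. Otherwise it follows from $\Delta_Y\le1$. $\hfill\Box$

\subsection{Lower bound on the temperature}
\begin{lemma}\label{lemDG}
Given $\t_*\in(0,1)$, there is $\varepsilon_0>0$, independent of $x_1$, with the following property. If $\delta\le\varepsilon_0$, if $\t\ge1-\varepsilon_0$ at $x=0$, and if $E\le\varepsilon_0$ on $[0,x_1]$, then $\t\ge\f12(1+\t_*)$ on $[0,x_1]$.
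\end{lemma}

\noindent{\bf Proof.} In the variables $(t,z)$,
\begin{align}\label{super}
T_t-zT_z-\s^{-1}(kT_z)_z\ge0 .
\end{align}
Let $o(1)$ denote quantities that tend to $0$ with $\varepsilon_0$, uniformly in $t$ and in the solution. By Lemma \ref{lemMises},
\[
\|u-\bar u\|_{L^\infty}+\|h(u)-\bar T\|_{L^\infty}+\|(\bar T-T)_+\|_{L^2}=o(1).
\]
In particular $T\ge\bar T-o(1)$ at $t=0$. Put $\nu:=(1-\t_*)T_e/10$. Choose $0<z_1<z_2$ with $\bar T(z_1)\ge T_w-\nu$ and $\bar T(z_2)\le T_e+\nu$.

1. For $z\ge z_2$, the minimum principle gives $T\ge(1-\varepsilon_0)T_e\ge\bar T-2\nu$.

2. Cover $[z_1,z_2]$ by the middle halves of finitely many compact intervals $I\subset(0,\infty)$ on which $\bar T$ oscillates by at most $\nu$. On such an interval let $V:=(\min_I\bar T-\nu-T)_+$. By \eqref{super}, $V$ is a weak subsolution of
\[
V_t=zV_z+\s^{-1}(\tilde kV_z)_z,\qquad \tilde k:=u\min(T,T_w)^{-\alpha}.
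\]
On $I$ the coefficient $\tilde k$ lies between two fixed positive constants. Since $V=0$ at $t=0$, we may extend $V$ by zero to $t<0$. We have $\|V(t)\|_{L^2(I)}=o(1)$. The local boundedness estimate (T1) of Appendix \ref{appA}, on time intervals of length one, gives $V\le\nu$ on the middle half of $I$. Thus $T\ge\bar T-3\nu$ on $[z_1,z_2]$.

3. On $[0,z_1]$, the function $V:=(T_w-4\nu-T)_+$ vanishes at $t=0$ and at $z=z_1$. At the wall either $V=0$ or $kT_z=0$. Testing \eqref{super} with $V$ gives $\f d{dt}\int_0^{z_1}V^2dz\le0$, so $V=0$.

Altogether $T\ge\bar T-4\nu\ge h(u)-5\nu$. Hence $\t\ge1-5\nu/T_e=\f12(1+\t_*)$. $\hfill\Box$

\section{Proof of Theorems \ref{thm2} and \ref{thm3}}\label{sec5}

A {\it weak solution} for NBC is a pair $(u,T)$ of functions of $(x,\psi)\in\R_+^2$ with the following properties.
\begin{itemize}
\item $0<u\le1$ and $\inf T>0$. For almost every $x$, $u$ is nondecreasing in $\psi$ and $u(x,0+)=0$.
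\item $u_\psi,T_\psi\in L^1_{loc}$. For every finite $L$ we have $1-u\in L^\infty(0,L;L^1)$, $T-T_e\in L^\infty(0,L;L^2)$, and $\sqrt k\,u_\psi,\ \sqrt k\,T_\psi\in L^2((0,L)\times\R_+)$.
\item The conservative form of \eqref{VM},
\begin{align}\label{cons}
u_x=(ku_\psi)_\psi,\qquad \big(T+\tfrac12u^2\big)_x=\big(\s^{-1}kT_\psi+kuu_\psi\big)_\psi,
\end{align}
holds weakly with initial data $(u_0,T_0)$. In the second equation the test functions need not vanish at $\psi=0$, which expresses NBC.
\end{itemize}
The physical coordinate is $y=\int_0^\psi T/u\,d\psi'$. We set $\Delta_Y(x)=1$ if this does not produce a $C^1$ velocity and a continuous temperature on $[0,YX]$.

\medskip
\noindent{\it Step 1. The bound $\t\ge\t_*$.} In Theorem \ref{thm3}, \eqref{minT} and $h\le T_w$ give $\t\ge\t_*$ for all $x$.

In Theorem \ref{thm2} we first choose $\t_*$. By Lemma \ref{lemmono}, as $\t_*\to1$ the conditions \eqref{H}, divided by $q_*^2$, become
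\[
d>\tfrac52\qquad\mbox{and}\qquad(1+\s)^2<2\s d .
\]
The second follows from the first, because $(1+\s)^2\le\f92\s$ on $[\f12,1]$. So we can fix $\t_*<1$ satisfying \eqref{H}.

Let $\varepsilon$ and $\delta$ be small. As long as $\t\ge\t_*$, Proposition \ref{prop} gives $E\le E(0)+C\delta\le\varepsilon_0$. Lemma \ref{lemDG} then improves the bound to $\t\ge\f12(1+\t_*)$. The function $x\mapsto\inf\t$ is continuous, since $\t\to1$ as $\psi\to\infty$ locally uniformly in $x$. Therefore $\t\ge\t_*$ for all $x$.

In both theorems, then, \eqref{main} holds on the whole interval of existence, for regular solutions and for all small $\delta>0$.

\medskip
\noindent{\it Step 2. Regular solutions.} Take $\delta=0$ in \eqref{main} and note that $dt=dx/X^2$. Lemma \ref{lemMises} gives \eqref{C1}, and Lemma \ref{lemphys} gives \eqref{C2}. This proves (a).

\medskip
\noindent{\it Step 3. Estimates uniform in $\delta$.} Fix $L<\infty$. Constants may now depend on $L$ and the data, but not on $\delta$. By \eqref{trace} and \eqref{main},
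\begin{align}\label{drag}
\int_0^Lku_\psi|_{\psi=0}\,dx\le C .
\end{align}
Integrating the first equation of \eqref{app}, and testing it with $1-u$, we obtain
\[
\sup_{x\le L}\int(1-u)\,d\psi+\iint ku_\psi^2\le C .
\]
Let $V=T-T_e$ and $\phi(u)=(2-u)^{-1/2}$. Since $\phi'>0$, the boundary term has a good sign, and
\begin{align*}
\f d{dx}\int\phi V^2d\psi&+\int k\Big[\phi''V^2u_\psi^2+2\big(1+\tfrac1\s\big)\phi'Vu_\psi T_\psi+\tfrac2\s\phi T_\psi^2\Big]d\psi\\
&\le2\int\phi|V|ku_\psi^2\,d\psi .
\end{align*}
The bracket is positive definite in $(Vu_\psi,T_\psi)$, because $\phi\phi''=3\phi'^2$ and $(1+\s)^2<6\s$. Young's inequality now gives
\begin{align}\label{TL2}
\sup_{x\le L}\int V^2d\psi+\iint k\big(T_\psi^2+V^2u_\psi^2\big)\le C .
\end{align}

The bound on $\int\bm w\Psi(N)$ makes $\bm N$ uniformly integrable on $[\delta,\f12]$. So $\psi=X\int_\delta^u\bm N$ tends to $0$ with $u$, uniformly in $\delta$ and $x\le L$. In other words, $u$ is bounded below on compact subsets of $\{\psi>0\}$. On such sets $k^{-1/2}$ is bounded in $L^4$ by \eqref{TL2}, and hence $u_\psi,T_\psi$ are bounded in $L^{4/3}$. Similarly, $(u^{3/2})_\psi=\f32T^{\alpha/2}\sqrt k\,u_\psi$ is locally bounded in $L^{4/3}$ up to the wall.

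\medskip
\noindent{\it Step 4. The limit $\delta\to0$.} By \eqref{app}, $u_x$ and $T_x$ are bounded in $L^1(0,L;H^{-2}_{loc})$. By the compactness theorem (T4) of Appendix \ref{appA}, a subsequence of $(u,T)$ converges in $L^1_{loc}$ and almost everywhere. The functions $\sqrt k$ are uniformly bounded and converge almost everywhere. Hence $\sqrt k\,u_\psi$, $\sqrt k\,T_\psi$ and the fluxes in \eqref{cons} converge weakly in $L^2$ to the corresponding expressions for the limit. The bound on $(u^{3/2})_\psi$ preserves the condition $u(x,0+)=0$.

The approximate solutions satisfy the energy law in \eqref{cons} up to two errors. The first is the wall flux $\delta ku_\psi$, which tends to $0$ in $L^1(0,L)$ by \eqref{drag}. The second is $(1-\chi(\delta T))ku_\psi^2$, whose integral is $O(\delta^2)$ by \eqref{TL2}. After a diagonal argument in $L$, the limit is a global weak solution.

Estimate \eqref{C1} follows for almost every $x$ from Lemma \ref{lemMises}, \eqref{main} and Fatou's lemma.

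For \eqref{C2}, let $r(x):=\liminf_{\delta\to0}(E+D)(x)$ along the subsequence. By \eqref{main} and Fatou's lemma,
\[
\int_0^\infty r(x)(1+x)^{\lambda-1}dx\le C\CE(0).
\]
Take an $x$ at which $(u,T)$ converges for almost every $\psi$ and $r(x)$ is small. By \eqref{H1}, along a further subsequence $(R,\t)$ converges locally uniformly on $(0,u_1]$, and the limit is within $C\sqrt{r(x)}$ of $(1,1)$ in $H^1(0,u_1)$. Passing to the limit in $\psi=X\int_\delta^u\bm N$ shows that these are the quantities \eqref{RN} of the weak solution. The proof of Lemma \ref{lemphys} then gives $\Delta_Y(x)^2\le C_Yr(x)$. When $r(x)$ is not small, this inequality is trivial. This proves \eqref{C2}, and hence (b).

The explicit parameter ranges in both theorems are checked in Appendix \ref{appB}. $\hfill\Box$

\appendix
\section{Solvability of the Approximate Problem}\label{appA}
We use the following standard facts. The first three concern $V_x=(kV_\psi)_\psi+S$, with $k$ measurable and between two positive constants. Here $Q_r$ is a backward parabolic cylinder of radius $r$.
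\begin{itemize}
\item[(T1)] (De Giorgi--Nash--Moser; \cite[Ch.~III]{LSU}, \cite[Ch.~VI]{Lie}.) Let $S=0$. A nonnegative subsolution is bounded on an interior subcylinder by a constant times its $L^2$ norm on the whole cylinder; a bounded drift is allowed. Solutions satisfy $\operatorname{osc}_{Q_\varrho}V\le C(\varrho/r)^\beta\operatorname{osc}_{Q_r}V$ for some $\beta\in(0,\f12]$. For cylinders that meet $x=0$ and Lipschitz data, one adds $Cr$ on the right.
\item[(T2)] (Aronson \cite{Aro}.) The fundamental solution has a Gaussian upper bound. In one space dimension it is therefore at most $C$ divided by the parabolic distance.
\item[(T3)] (Schauder; \cite[Ch.~IV]{Lie}.) If $k$ is H\"older continuous, $S$ is bounded and the data have a H\"older continuous derivative, then $V_\psi$ is H\"older continuous. Higher regularity of $k$ and $S$ gives the usual higher estimates.
\item[(T4)] (Simon \cite{Sim}.) For a bounded interval $I$, a family bounded in $L^{4/3}(0,L;W^{1,4/3}(I))$ whose $x$-derivatives are bounded in $L^1(0,L;H^{-2}(I))$ is precompact in $L^{4/3}((0,L)\times I)$.
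\end{itemize}

\noindent{\bf Proof of Lemma \ref{lemapp}.} Constants here may depend on $\delta$ and on a finite interval in $x$.

1. Extend $u-\delta$ oddly, and $T$ and $k$ evenly, to $\psi<0$. The extended data have Lipschitz derivatives. The principal part of \eqref{app} is diagonal, so (T3) and the usual fixed point argument give a local solution. It continues as long as $k$ stays between positive constants and $(u,T)$ stays bounded in some space $C^{1+\beta}_\psi$. The maximum principle gives $\delta\le u\le1$ and $\inf T_0\le T\le2/\delta$ for $\psi\ge0$, which settles the first requirement.

2. By (T1), $u$ is H\"older continuous with some exponent $\beta$. Caccioppoli's inequality then gives $\iint_{Q_r}u_\psi^2\le Cr^{1+2\beta}$ for $r\le1$.

On a cylinder $Q_r$ write $T=T_1+T_2$, where $T_2$ is the Duhamel integral of the source restricted to $Q_r$. Summing (T2) over dyadic parabolic distances gives $|T_2|\le Cr^{2\beta}$. Applying (T1) to $T_1$, we get
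\[
\operatorname{osc}_{Q_\varrho}T\le C(\varrho/r)^\beta\operatorname{osc}_{Q_r}T+Cr^{2\beta}.
\]
By iteration $T$ is H\"older continuous, and hence so is $k$. Now (T3) bounds $u_\psi$ in a H\"older space. The source is then bounded, and (T3) bounds $T_\psi$ as well. Thus the solution is global. Smoothness away from the corner follows by bootstrapping on the half-line.

3. For smooth $k$ on the line, the maximum principle for $(u_\psi)_x=(ku_\psi)_{\psi\psi}$ gives $u_\psi\ge0$. The same holds for our $k$, by mollification and uniqueness for the linear equation. For $x>0$, the strong maximum principle and Hopf's lemma give $u_\psi>0$.

Finally, $k_\psi$ is bounded, so $C\exp(Cx)(1+\psi)^{-3}$ is a barrier for $1-u$. By (T3) the derivatives of $u$ have the same decay. The same argument then applies to $T-T_e$. $\hfill\Box$

\section{The Explicit Parameter Ranges}\label{appB}
The factor $\f{2\s-1}{\s(1-\s)}=\f1{1-\s}-\f1\s$ in \eqref{d} increases with $\s$. It equals $\f32$ at $\s=\f23$ and $\f83$ at $\s=\f34$. Since $T_w/(T_w-T_e)>1$, this proves the last sentence of Theorem \ref{thm2}.

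In Theorem \ref{thm3}, the assumption $T_0\ge T_e$ means that $\t_*=T_e/T_w$. By Lemma \ref{lemmono}, \eqref{H} is preserved when $d$ or $\t_*$ is increased.

\smallskip
\noindent{\it Case (i).} For NBC, Theorem \ref{thm1} gives $T_w/T_e\le1+0.2M^2$, which is at most $10.8$ when $M\le7$. If $T_w/T_e\le10.8$, then $d>10$. It therefore suffices to check \eqref{H} with $d=10$ and $\t_*=1/10.8$. To four decimals,
\[
q_*=0.7702,\qquad f(1+q_*)=0.1991,\qquad f(\t_*)=1.4721 .
\]
In the first inequality the left side is below $7.2$ and the right side above $7.7$. In the second, the left side is below $1.8$ and the right side above $1.9$.

\smallskip
\noindent{\it Case (ii), $\s<1$.} Here $q_*\le\f25$ and $\alpha(1-\t_*)\le1-\t_*^\alpha\le\f27$, so $d\ge\f{21}4$. Therefore
\[
\f{d+2}{4d-1}\le\f{29}{80}<0.39<\f{f(7/5)}{(2/5)^2}\le\f{f(1+q_*)}{q_*^2}.
\]
For the second inequality use $f(\t_*)\ge\f12(1-\t_*)\log(1/\t_*)$ and $(1+q_*)\log(1+q_*)\ge q_*$. It then suffices that
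\[
(1+\s)^2(1-\s)\,q_*<2(2\s-1)(1-\s q_*).
\]
The left side is at most $\f{25}{27}\cdot\f25$, and the right side is at least $\f23\cdot\f35=\f25$.

\begin{thebibliography}{99}
\bibitem{Aro} D. G. Aronson, Bounds for the fundamental solution of a parabolic equation, Bull. Amer. Math. Soc. 73 (1967), 890--896.
\bibitem{CT} J. A. Carrillo, G. Toscani, Asymptotic $L^1$-decay of solutions of the porous medium equation to self-similarity, Indiana Univ. Math. J. 49 (2000), 113--142.
\bibitem{Daf} C. M. Dafermos, The second law of thermodynamics and stability, Arch. Rational Mech. Anal. 70 (1979), 167--179.
\bibitem{FN} E. Feireisl, A. Novotn\'y, Weak--strong uniqueness property for the full Navier--Stokes--Fourier system, Arch. Ration. Mech. Anal. 204 (2012), 683--706.
\bibitem{GZ} C. Gao, C. Zhao, Sharp asymptotic behavior of the steady pressure-free Prandtl system, arXiv:2504.11870.
\bibitem{GGW} S. Gong, Y. Guo, Y.-G. Wang, Boundary layer problems for the two-dimensional compressible Navier--Stokes equations, Anal. Appl. 14 (2016), 1--37.
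\bibitem{GW1} Y. Guo, Y. Wang, Steady Prandtl layer for compressible fluids, arXiv:2509.13988.
\bibitem{GW2} Y. Guo, Y. Wang, Validity of Prandtl expansion for steady compressible Navier--Stokes--Fourier flows, arXiv:2501.13360.
\bibitem{HW} D. Ho, H. K. Wilson, On the existence of a similarity solution for a compressible boundary layer, Arch. Rational Mech. Anal. 27 (1967), 165--174.
\bibitem{Iyer} S. Iyer, On global-in-$x$ stability of Blasius profiles, Arch. Ration. Mech. Anal. 237 (2020), 951--998.
\bibitem{IM} S. Iyer, N. Masmoudi, Global-in-$x$ stability of steady Prandtl expansions for 2D Navier--Stokes flows, arXiv:2008.12347.
\bibitem{JLY} H. Jia, Z. Lei, C. Yuan, Sharp asymptotic stability of Blasius profile in the steady Prandtl equation, arXiv:2408.13747.
\bibitem{KV} M.-J. Kang, A. Vasseur, Contraction property for large perturbations of shocks of the barotropic Navier--Stokes system, J. Eur. Math. Soc. 23 (2021), 585--638.
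\bibitem{LSU} O. A. Ladyzhenskaya, V. A. Solonnikov, N. N. Ural'tseva, {\it Linear and Quasi-linear Equations of Parabolic Type}, Amer. Math. Soc., 1968.
\bibitem{LW} Y. Li, Y. Wang, Asymptotic stability of steady Prandtl equations with suction, arXiv:2609.25702.
\bibitem{Lie} G. M. Lieberman, {\it Second Order Parabolic Differential Equations}, World Scientific, 1996.
\bibitem{MS} J. B. McLeod, J. Serrin, The existence of similar solutions for some laminar boundary layer problems, Arch. Rational Mech. Anal. 31 (1968), 288--303.
\bibitem{OS} O. A. Oleinik, V. N. Samokhin, {\it Mathematical Models in Boundary Layer Theory}, Chapman \& Hall/CRC, 1999.
\bibitem{Pel} L. A. Peletier, On the asymptotic behavior of velocity profiles in laminar boundary layers, Arch. Rational Mech. Anal. 45 (1972), 110--119.
\bibitem{Sch} H. Schlichting, K. Gersten, {\it Boundary-Layer Theory}, 8th ed., Springer, 2000.
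\bibitem{Serrin} J. Serrin, Asymptotic behaviour of velocity profiles in the Prandtl boundary layer theory, Proc. Roy. Soc. London Ser. A 299 (1967), 491--507.
\bibitem{Sim} J. Simon, Compact sets in the space $L^p(0,T;B)$, Ann. Mat. Pura Appl. 146 (1987), 65--96.
\bibitem{WZ} Y. Wang, Z. Zhang, Asymptotic behavior of the steady Prandtl equation, arXiv:2109.02848.
\bibitem{WZh} Y.-G. Wang, Y.-L. Zhao, Well-posedness of the compressible boundary layer equations with data in the Gevrey class, arXiv:2604.15878.
\end{thebibliography}

\end{document}
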